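\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\CP{\mathbb{CP}}
\newcommand\Fcal{\mathcal{F}}
\newcommand\Gcal{\mathcal{G}}
\newcommand\Hcal{\mathcal{H}}
\newcommand\Kcal{\mathcal{K}}
\newcommand\Rcal{\mathcal{R}}
\newcommand\Dscr{\mathscr{D}}
\newcommand\Oscr{\mathscr{O}}
\newcommand\Sscr{\mathscr{S}}
\newcommand\Id{\mathrm{Id}}
\newcommand\dist{\operatorname{dist}}
\newcommand\sign{\operatorname{sign}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
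\newcommand\ii{\mathrm{i}}
\newcommand\ol{\overline}

\begin{document}

\begin{center}
{\bf\LARGE Global Frobenius charts and holomorphic\\[1mm] foliations of Stein manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.6cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We show that every nonsingular holomorphic foliation near a compact convex set in $\C^n$
is the pullback of a nonsingular holomorphic foliation of all of $\C^n$ by an injective
holomorphic map arbitrarily close to the identity. This solves the Runge approximation problem
for holomorphic foliations in every dimension and codimension. We deduce the existence part
of Haefliger's h-principle on Stein manifolds, with approximation and with no change of the
complex structure. In particular, a complex subbundle of corank $q$ in the tangent bundle of
a Stein manifold is homotopic to the tangent bundle of a holomorphic foliation if and only if
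the classifying map of its normal bundle lifts to $B\Gamma_q^\C$.

\vspace*{0.2cm}
\noindent{\bf Keywords}\hspace*{0.1cm} holomorphic foliation, Runge approximation, Stein manifold,
Haefliger structure, h-principle

\vspace*{0.1cm}
\noindent{\bf MSC (2020):}\hspace*{0.1cm} 32E30; 32E10, 32M25, 32Q56, 57R32}
\end{quote}

\section{Introduction and main results}\label{sec:intro}

A {\em holomorphic foliation} $\Fcal$ of codimension $q$ on a complex manifold $X$ of
dimension $n>q\ge1$ is given by an involutive holomorphic subbundle $T\Fcal\subset TX$ of corank $q$.
Its normal bundle is $\nu(\Fcal)=TX/T\Fcal$. All foliations in this paper are nonsingular.
The theorem of Frobenius provides coordinates near each point in which the leaves are the fibres
of the projection $\C^n\to\C^q$, so foliations have no local invariants.
On a ball they can already have complicated dynamics. For example, let $g=xy-1$. The $1$-form
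\[
	dg+g\,(y-1+\ii xy^2)\,dx
\]
has no zeros on $\C^2$, and the holonomy of its leaf $\{g=0\}$ along the circle $|x|=1$ has
multiplier $e^{2\pi}$. This foliation has no nonconstant first integral on a ball containing that circle.

The {\em Runge problem for foliations} asks whether every holomorphic foliation near a compact
convex set in $\C^n$ can be approximated by holomorphic foliations of $\C^n$. It was posed by
Forstneri\v c \cite[Problem 9.16.8]{F17}; see also the paragraph preceding \cite[Problem 1.4]{F20}.
The answer is positive for foliations by curves, by the Oka--Grauert principle, because every line
field is involutive. It is also positive for foliations defined by a submersion to $\C^q$ \cite{F03}
or to certain other flexible manifolds \cite{F04}. In general, involutivity is a nonlinear system of
differential equations, and polynomial approximation of $T\Fcal$ destroys it.

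We solve the problem in a strong form: the approximating foliation contains an exact copy
of the given one, including its holonomy. The proof occupies Sections \ref{sec:structures} and \ref{sec:convex}.

\begin{theorem}\label{th:runge}
Let $\Fcal$ be a holomorphic foliation on a neighborhood of a compact convex set $K\subset\C^n$.
There is an open neighborhood $W$ of $K$ with the following property. For every $\epsilon>0$ there
exist a holomorphic foliation $\Fcal'$ of $\C^n$ and an injective holomorphic map
$\phi\colon W\to\C^n$ such that
\[
	\phi^*\Fcal'=\Fcal|_W \qquad\text{and}\qquad \sup_{z\in W}|\phi(z)-z|<\epsilon .
\]
In particular, $T\Fcal$ is a uniform limit on $K$ of tangent bundles of holomorphic foliations of $\C^n$.
\end{theorem}

A similar point of view appears in the work of Alarc\'on and Forstneri\v c \cite{AF}. They enlarge the
local Darboux charts of a complex contact manifold to a single chart around a whole noncompact
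Legendrian curve, and then solve approximation problems in the model.
The map $\phi$ above is a chart of the same kind, a {\em global Frobenius chart} around $K$.
We never perturb the equations of $\Fcal$; we only change coordinates. Since holonomy is an invariant,
the model $(\C^n,\Fcal')$ must depend on $\Fcal$, and it has to be constructed together with the chart.

Our main application concerns the existence of foliations on Stein manifolds, and it is stated in
the language of Haefliger \cite{H70,H71}. Let $\Gamma$ be the groupoid of germs of a pseudogroup
of local biholomorphisms of $\C^q$, with the sheaf topology. The principal case is the groupoid
$\Gamma_q^\C$ of all biholomorphic germs. A {\em $\Gamma$-cocycle} on a topological space consists of an
open cover $\{U_i\}$ and continuous maps $f_i\colon U_i\to\C^q$ and $\gamma_{ij}\colon U_i\cap U_j\to\Gamma$,
where $\gamma_{ij}(x)$ is a germ at $f_j(x)$ with value $f_i(x)$, and $\gamma_{ik}=\gamma_{ij}\gamma_{jk}$.
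Two cocycles define the same {\em $\Gamma$-structure} $\Hcal$ if both are contained in a third one.
The derivatives of the germs $\gamma_{ij}(x)$ define a complex vector bundle $\nu(\Hcal)$ of rank $q$.
If the space is a complex manifold and the $f_i$ are holomorphic submersions, then $\Hcal$ is a
{\em $\Gamma$-foliation}. A $\Gamma_q^\C$-foliation is just a holomorphic foliation of codimension $q$.
A smaller groupoid prescribes a transverse structure.

A {\em formal $\Gamma$-foliation} on a complex manifold $X$ is a pair $(\Hcal,\theta)$, where $\Hcal$ is a
$\Gamma$-structure on $X$ and $\theta\colon TX\to\nu(\Hcal)$ is a continuous surjective complex vector bundle map.
It is {\em holonomic} on an open set if $\Hcal$ is a $\Gamma$-foliation there and $\theta$ is given by the
differentials $df_i$. A {\em homotopy} of formal $\Gamma$-foliations is a $\Gamma$-structure on
$X\times[0,1]$ together with a surjection from the pullback of $TX$ onto its normal bundle.
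In Section \ref{sec:hprinciple} we prove the following h-principle.

\begin{theorem}\label{th:hprinciple}
Let $X$ be a Stein manifold of dimension $n>q$ with a complete Riemannian distance,
and let $K\subset X$ be a compact $\Oscr(X)$-convex set, possibly empty.
Let $(\Hcal,\theta)$ be a formal $\Gamma$-foliation on $X$ which is holonomic near $K$.
There is a neighborhood $W$ of $K$ such that, for every $\epsilon>0$, the pair $(\Hcal,\theta)$ is homotopic to a
$\Gamma$-foliation $\Fcal'$ of $X$ satisfying $\phi^*\Fcal'=\Hcal|_W$ for an injective holomorphic map
$\phi\colon W\to X$ with $\dist(\phi,\Id)<\epsilon$.
\end{theorem}

This reduces the existence of holomorphic foliations on Stein manifolds to homotopy theory.
Denote by $B\Gamma_q^\C\to BGL_q(\C)$ the map which classifies the normal bundle of the universal
$\Gamma_q^\C$-structure \cite{H71}.

\begin{corollary}\label{cor:subbundle}
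Let $X$ be a Stein manifold, and let $E\subset TX$ be a topological complex subbundle of corank $q$,
where $1\le q<\dim X$. The following conditions are equivalent.
\begin{enumerate}[\rm (a)]
\item $E$ is homotopic, through complex subbundles, to the tangent bundle of a holomorphic foliation of $X$.
\item There are a complex manifold $Z$ with a holomorphic foliation $\Gcal$ of codimension $q$, and a
continuous map $f\colon X\to Z$, such that $TX/E\cong f^*\nu(\Gcal)$ topologically.
The foliation of a $q$-dimensional manifold by points is allowed here.
\item The classifying map $X\to BGL_q(\C)$ of $TX/E$ lifts, up to homotopy, to $B\Gamma_q^\C$.
\end{enumerate}
\end{corollary}

For smooth foliations of open manifolds, the corresponding statement is Haefliger's theorem \cite{H70},
which rests on work of Gromov and Phillips. On Stein manifolds, Forstneri\v c proved (a) when
$TX/E$ is trivial or flat \cite[Corollary 2.9 and Theorem 7.1]{F03}. He also proved it when
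$TX/E\cong f^*TZ$ for a $q$-dimensional manifold $Z$ having a Runge property for submersions from convex sets
\cite[Theorem 2.1]{F04}. Condition (b) asks nothing of $Z$, which may be hyperbolic.
The h-principles in \cite{FS,GS} apply to many open differential relations, but they yield solutions only
on a thin Stein domain in $X$, or after a deformation of the complex structure.
We do not treat the uniqueness part of Haefliger's classification.

In low dimensions the criterion becomes explicit. Both corollaries are proved in Section \ref{sec:subbundles}.

\begin{corollary}\label{cor:low}
Let $X$ and $E$ be as in Corollary \ref{cor:subbundle}, and assume that $X$ is homotopy equivalent to a
CW complex of dimension at most $d$. (One may always take $d=\dim_\C X$.)
\begin{enumerate}[\rm (i)]
\item If $d=3$, then $E$ is homotopic to the tangent bundle of a holomorphic foliation.
\item If $d=4$ and $q=1$, the same holds provided that $c_1(TX/E)^2=0$ in $H^4(X;\Z)$.
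This condition is also necessary if $H^4(X;\Z)\to H^4(X;\C)$ is injective.
\end{enumerate}
\end{corollary}

Let us describe the main step. Suppose that a real hyperplane cuts $K$ into two halves, and that each half has a
global chart. The two models agree, up to a small change of coordinates, only on a neighborhood $U$ of the cut.
We construct a locally biholomorphic map $u$ on an arbitrarily large ball, close to the identity on $K$,
such that $u^{-1}(U)$ separates the ball. The pullbacks of the two models by $u$ can then be glued along
$u^{-1}(U)$. For boxes, $u$ is given by a formula. For other convex sets, we regard $u$ and the separation as a
geometric structure in its own right, and we apply the induction hypothesis to that structure.

Several ingredients are due to others. All gluing is done by Forstneri\v c's splitting lemma for biholomorphic maps
\cite{F03}, and Section \ref{sec:hprinciple} follows the induction scheme of \cite{F03,F04}.
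Shears by high powers, as in Lemma \ref{lem:box}, are familiar from the constructions of
Fatou--Bieberbach domains by Stens\o nes \cite{St} and Globevnik \cite{Gl}.
The closest recent work is that of OpenAI \cite{OAI} and of An, Du, Guo, Wang and Xie \cite{ADGWX}; the latter paper
shows that the Oka property is local in the Euclidean topology. These papers also pass from local extension
to products of planar sets by means of polynomial source coordinates, and from there to convex sets by removing real faces.
Their theorems concern maps to a complex manifold, with no condition on the differential.
They do not apply here, since a leaf space is in general not a manifold and the rank has to be preserved.

\section{Structures with entire local models}\label{sec:structures}

Fix $n\ge2$. We write {\em $\phi_k\to\Id$ on $W$} if the $\phi_k$ are injective holomorphic maps on the open set $W$
which converge uniformly to the identity. Finitely many terms of a sequence are discarded when needed.
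The following standard fact is used without comment. If equidimensional holomorphic maps converge uniformly
on $W$ to an injective map $f$, then they are eventually injective on any given $W'\Subset W$, and their
inverses converge to $f^{-1}$ on compact subsets of $f(W')$.

\begin{definition}\label{def:sheaf}
A {\em sheaf of structures} $\Sscr$ assigns a set $\Sscr(V)$ to every $n$-dimensional complex manifold $V$, and
a map $\phi^*\colon\Sscr(V')\to\Sscr(V)$ to every local biholomorphism $\phi\colon V\to V'$.
The assignment is functorial and defines a sheaf of sets on each manifold.
We say that $\Sscr$ is {\em of Darboux type} if every $s\in\Sscr(V)$ has, near every point, the form $\psi^*s_0$
for a holomorphic chart $\psi$ and some $s_0\in\Sscr(\C^n)$.
\end{definition}

We need two examples. The first is the sheaf of $\Gamma$-foliations. The transition germs
of a $\Gamma$-foliation are determined by its submersions, so it is the same thing as a maximal atlas of
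submersions, and the sheaf axiom holds. The projection $\C^n\to\C^q$ defines the model $s_0$.

The second example depends on an open set $U\subset\C^n$. Let $\Dscr_U(V)$ be the set of pairs $(u,c)$, where
\begin{equation}\label{eq:DU}
\begin{gathered}
	u\colon V\to\C^n \ \text{ is locally biholomorphic},\\
	c\colon V\setminus u^{-1}(U)\to\{+,-\}\ \text{ is locally constant}.
\end{gathered}
\end{equation}
Pullback is composition. Locally, $(u,c)$ is the pullback by $u$ of one of the two elements
$(\Id,+)$ and $(\Id,-)$ of $\Dscr_U(\C^n)$. Hence $\Dscr_U$ is of Darboux type.

In this section and the next one, a {\em structure} is a section of any sheaf of Darboux type.

\begin{definition}\label{def:extendable}
A structure $s$ defined near a compact set $K\subset\C^n$ is {\em extendable from $K$} if there is a bounded
open neighborhood $W$ of $K$ in the domain of $s$ with the following property. For every open ball
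$B\supset\ol W$ there are $s_k\in\Sscr(B)$ and maps $\phi_k\to\Id$ on $W$ with $\phi_k^*s_k=s|_W$.
Such a set $W$ is called {\em admissible} for $s$.
The set $K$ is {\em good} if every structure defined near $K$, in every sheaf of Darboux type, is extendable from $K$.
\end{definition}

It suffices to test large balls $B$. Open subsets of admissible sets are admissible, so extendability passes to
compact subsets of $K$. Conjugating the maps $\phi_k$ shows that a holomorphic automorphism of $\C^n$ takes good sets
to good sets.

\begin{lemma}\label{lem:point}
Every point of $\C^n$ is good.
\end{lemma}

\begin{proof}
Write $s=\psi^*s_0$ on a ball $W'$ around the point, so small that $\psi(W')$ is convex.
By Anders\'en and Lempert \cite{AL}, a biholomorphic map from a convex domain in $\C^n$ onto a Runge domain
is a locally uniform limit of automorphisms of $\C^n$. Let $\Psi_k$ be automorphisms converging to $\psi$.
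On a smaller ball, take $\phi_k=\Psi_k^{-1}\circ\psi$ and $s_k=\Psi_k^*s_0$.
\end{proof}

A {\em Stein compact} is a compact set with a basis of Stein neighborhoods.

\begin{lemma}\label{lem:glue}
Let $A^-$ and $A^+$ be compact sets in an $n$-dimensional complex manifold whose union is a Stein compact.
Let $O^\pm\supset A^\pm$ be open, and let $s_k^\pm\in\Sscr(O^\pm)$.
Assume that $\gamma_k\to\Id$ on a neighborhood $N$ of $A^-\cap A^+$, and that $\gamma_k^*s_k^+=s_k^-$ on $N$.
Then there are open sets $\Omega^\pm\supset A^\pm$, maps $\alpha_k^\pm\to\Id$ on $\Omega^\pm$, and structures
$s_k\in\Sscr(\Omega^-\cup\Omega^+)$ such that
\begin{equation}\label{eq:glue}
	\gamma_k\circ\alpha_k^-=\alpha_k^+\ \text{ on }\Omega^-\cap\Omega^+,\qquad
	s_k=(\alpha_k^\pm)^*s_k^\pm\ \text{ on }\Omega^\pm .
\end{equation}
\end{lemma}

\begin{proof}
Replace $A^\pm$ by small compact relative neighborhoods in $A^-\cup A^+$. The hypotheses persist, and now
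$\ol{A^-\setminus A^+}\cap\ol{A^+\setminus A^-}=\varnothing$.
For a pair with this property whose union is a Stein compact, the splitting lemma \cite[Theorem 4.1]{F03} says
the following. An injective holomorphic map $\gamma$ on $N$ which is close enough to the identity
equals $\alpha^+\circ(\alpha^-)^{-1}$ near $A^-\cap A^+$, where $\alpha^\pm$ are injective holomorphic maps
near $A^\pm$. The neighborhoods do not depend on $\gamma$, and $\alpha^\pm$ tend to the identity with $\gamma$.

Apply this to $\gamma_k$, and choose $\Omega^\pm\Subset O^\pm$ so small that the first identity in \eqref{eq:glue} holds.
On $\Omega^-\cap\Omega^+$ we then have
$(\alpha_k^+)^*s_k^+=(\alpha_k^-)^*\gamma_k^*s_k^+=(\alpha_k^-)^*s_k^-$, so the second formula defines $s_k$.
\end{proof}

\begin{lemma}\label{lem:bump}
Let $A^-\cup A^+$ be a Stein compact as above. Assume that a neighborhood of $A^+$ is identified
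biholomorphically with an open set in $\C^n$, in such a way that $A^-\cap A^+$ is good or empty.
Given a structure $s$ near $A^-$, there are structures $s_k$ near $A^-\cup A^+$ and maps $\phi_k\to\Id$
on a neighborhood of $A^-$ such that $\phi_k^*s_k=s$.
\end{lemma}

\begin{proof}
Extendability of $s$ from $A^-\cap A^+$ gives structures $s_k^+$ on a fixed neighborhood of $A^+$, and maps
$\gamma_k\to\Id$ on a neighborhood of $A^-\cap A^+$, with $\gamma_k^*s_k^+=s$. (If the intersection is empty, use any
entire model for $s_k^+$.) Apply Lemma \ref{lem:glue} with $s_k^-=s$, and put $\phi_k=(\alpha_k^-)^{-1}$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $W_0\Subset W_1\Subset\cdots$ be open sets exhausting a complex manifold $X$ with a complete Riemannian distance,
and let $\epsilon>0$. There are numbers $\epsilon_j>0$ with the following property. Suppose that for $j\ge1$ we are given
$s_j\in\Sscr(W_j)$ and injective holomorphic maps $\phi_j\colon W_j\to W_{j+1}$ with
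\[
	\phi_j^*s_{j+1}=s_j,\qquad \dist(\phi_j,\Id)<\epsilon_j .
\]
Then the limits $\Phi_j=\lim_{m\to\infty}\phi_m\circ\cdots\circ\phi_j$ exist, $\dist(\Phi_1,\Id)<\epsilon$, and both $\Phi_j$ and
$\Phi_j^{-1}$ are injective holomorphic maps on $W_{j-1}$. Moreover, there is $s\in\Sscr(X)$ such that
$\Phi_j^*s=s_j$ and $s=(\Phi_j^{-1})^*s_j$ on $W_{j-1}$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Choose open sets $W_{j-1}\Subset W_j'\Subset W_j$, and put $\delta_j=\sum_{i\ge j}\epsilon_i$.
If $\delta_1<\epsilon$, then $\Phi_j$ exists on $W_j$, is $\delta_j$-close to the identity, and satisfies
$\Phi_j=\Phi_{j+1}\circ\phi_j$. If each $\delta_j$ is small enough, then $\Phi_j$ is injective on $W_j'$,
$\Phi_j(W'_j)\supset\ol W_{j-1}$, and $\phi_j(W_j')\subset W'_{j+1}$.
The sets $\Phi_j(W'_j)$ therefore increase to $X$. The structures $(\Phi_j^{-1})^*s_j$ on these sets are compatible,
and they define $s$.
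\end{proof}

\section{Global charts around convex sets}\label{sec:convex}

We show here that all compact convex sets are good, and we deduce Theorem \ref{th:runge}.

Let $\lambda$ be a nonconstant complex affine function on $\C^n$, and put $H=\{\re\lambda=0\}$.
For a compact set $K$, let $K^\pm=K\cap\{\pm\re\lambda\ge0\}$. If $U$ is an open set containing $K\cap H$, then
\[
	d_U=(\Id,\ \sign\re\lambda)\in\Dscr_U\bigl(U\cup(\C^n\setminus H)\bigr)
\]
is a structure near $K$; see \eqref{eq:DU}. We say that {\em $H$ splits $K$} if $d_U$ is extendable from $K$
for every such $U$. The next lemma shows that these particular structures govern all the others.

\begin{lemma}\label{lem:union}
Assume that $H$ splits $K$. If a structure $s$ near $K$ is extendable from $K^-$ and from $K^+$,
then it is extendable from $K$.
\end{lemma}

\begin{proof}
Let $W^\pm\supset K^\pm$ be admissible for $s$, and choose an open set $U$ with
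$K\cap H\subset U\Subset W^-\cap W^+$. Let $W\supset K$ be admissible for $d_U$. Then $W\cap H\subset U$, and after
shrinking $W$ we have $W\cap\{\pm\re\lambda\ge0\}\subset W^\pm$. Fix open sets $K\subset W_1\Subset W_0\Subset W$.
We claim that $W_1$ is admissible for $s$.

Let $B\supset\ol W$ be a ball, and let $\epsilon>0$. Choose a ball $O\supset\ol B$. There are a structure $(u,c)$ of the
sheaf $\Dscr_U$ near $\ol O$ and an injective holomorphic map $\kappa\colon W\to B$ with
\begin{equation}\label{eq:kappa}
	\sup_W|\kappa-\Id|<\epsilon,\qquad u\circ\kappa=\Id,\qquad c\circ\kappa=\sign\re\lambda\ \text{ on }W\setminus U .
\end{equation}
These data are now fixed. The sets
\[
	A^\pm=\{z\in\ol B: u(z)\in\ol U\ \text{ or }\ c(z)=\pm\}
\]
are compact. Their union is $\ol B$, and their intersection is $\ol B\cap u^{-1}(\ol U)$.

Take a ball containing $u(\ol O)\cup\ol{W^-}\cup\ol{W^+}$. Choose structures $s_k^\pm$ on this ball and maps
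$\phi_k^\pm\to\Id$ on $W^\pm$ with $(\phi_k^\pm)^*s_k^\pm=s$. On a neighborhood of $\ol U$ we have
\[
	\delta_k:=\phi_k^+\circ(\phi_k^-)^{-1}\to\Id,\qquad \delta_k^*s_k^+=s_k^- .
\]
By compactness, there is $r>0$ such that $u$ is injective on every ball of radius $r$ with center $z\in\ol O$.
The image of this ball contains a ball around $u(z)$ whose radius is independent of $z$.
Hence $\delta_k$ lifts to maps $\gamma_k\to\Id$ on a neighborhood of $A^-\cap A^+$, with $u\circ\gamma_k=\delta_k\circ u$.
It follows that $\gamma_k^*(u^*s_k^+)=u^*s_k^-$. Lemma \ref{lem:glue}, applied to $u^*s_k^\pm\in\Sscr(O)$, gives
maps $\alpha_k^\pm\to\Id$ on open sets $\Omega^\pm\supset A^\pm$ and structures $s_k$ near $\ol B$ such that
\begin{equation}\label{eq:sk}
	\gamma_k\circ\alpha_k^-=\alpha_k^+\ \text{ on }\Omega^-\cap\Omega^+,\qquad
	s_k=(u\circ\alpha_k^\pm)^*s_k^\pm\ \text{ on }\Omega^\pm .
\end{equation}

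It remains to construct the chart. The open sets $V^\pm=W_0\cap(U\cup\{\pm\re\lambda>0\})$ cover $W_0$, and their
intersection is $W_0\cap U$. We have $V^\pm\subset W^\pm$, and $\kappa(V^\pm)\subset A^\pm$ by \eqref{eq:kappa}.
So for large $k$ the maps
\[
	\psi_k^\pm=(\alpha_k^\pm)^{-1}\circ\kappa\circ\phi_k^\pm\colon V^\pm\to\Omega^\pm
\]
are defined, and they converge uniformly to $\kappa$.

Let $z\in W_0\cap U$. For large $k$, uniformly in $z$, the points $\gamma_k(\kappa(\phi_k^-(z)))$ and $\kappa(\phi_k^+(z))$
lie within distance $r$ of $\kappa(z)$. Both are mapped by $u$ to $\phi_k^+(z)$, so they coincide.
Since $\kappa(z)\in A^-\cap A^+$, the point $\psi_k^-(z)$ lies in $\Omega^-\cap\Omega^+$, and \eqref{eq:sk} gives
$\alpha_k^+(\psi_k^-(z))=\kappa(\phi_k^+(z))$. This means that $\psi_k^-(z)=\psi_k^+(z)$.

Thus the maps $\psi_k^\pm$ define a single holomorphic map $\psi_k$ on $W_0$. By \eqref{eq:kappa} and \eqref{eq:sk},
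\[
	\psi_k^*s_k=(u\circ\kappa\circ\phi_k^\pm)^*s_k^\pm=(\phi_k^\pm)^*s_k^\pm=s\quad\text{on }V^\pm .
\]
For large $k$, the map $\psi_k$ is injective on $W_1$, maps it into $B$, and is $\epsilon$-close to the identity there.
As $W_1$ does not depend on $B$ or $\epsilon$, it is admissible.
\end{proof}

A {\em rectangle} is a set $[a,b]+\ii[a',b']\subset\C$, which may be a segment or a point.
A {\em box} is a product of rectangles. For a rectangle $Q$, let $Q(\delta)=Q+[-\delta,\delta]+\ii[-\delta,\delta]$.

\begin{lemma}\label{lem:box}
A box $K\subset\C^n$ is split by each hyperplane $\{\re z_j=t\}$ or $\{\im z_j=t\}$ that meets it.
Consequently, every box is good.
\end{lemma}

\begin{proof}
We may assume that $\lambda=z_1$ and $0\in K=Q_1\times\cdots\times Q_n$. Put $I=Q_1\cap\ii\R$.
Given an open set $U\supset K\cap H$, choose $\delta>0$ with
\begin{equation}\label{eq:delta}
	I(4\delta)\times Q_2(4\delta)\times\cdots\times Q_n(4\delta)\subset U .
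\end{equation}
We show that the interior $W$ of $\prod_jQ_j(\delta)$ is admissible for $d_U$. Note that
\begin{equation}\label{eq:away}
	|\re z_1|>4\delta\quad\text{on }W\setminus U .
\end{equation}
Let $B=\{|z|<R\}$ be a ball containing $\prod_jQ_j(4\delta)$.

Hilbert's lemniscate theorem \cite[Theorem 5.5.8]{R} gives polynomials $p_2,\ldots,p_n$ of one variable such that
\[
	\sup_{Q_j(2\delta)}|p_j|<1<\inf_{\C\setminus Q_j(3\delta)}|p_j| .
\]
The triangular automorphisms
\[
	\Psi_k(z)=\bigl(z_1+p_2(z_2)^k,\ z_2+p_3(z_3)^k,\ \ldots,\ z_{n-1}+p_n(z_n)^k,\ z_n\bigr)
\]
converge to the identity on $\prod_jQ_j(2\delta)$. For large $k$,
\begin{equation}\label{eq:thin}
	z\in\Psi_k^{-1}(B),\ \ |z_1|\le R\quad\Longrightarrow\quad z_j\in Q_j(3\delta)\ \text{ for }j=2,\ldots,n .
\end{equation}
Indeed, if $\Psi_k(z)\in B$ and $|z_{j-1}|\le R$, then $|p_j(z_j)|^k\le2R$. For large $k$ this forces $z_j\in Q_j(3\delta)$.
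In particular $|z_j|\le R$, and the argument can be repeated.

Fix such a $k$, and choose $T>R$ with $\Psi_k^{-1}(B)\subset\{|z|<T\}$. Put $J=\ii[-T,T]$.
For a function $g$ of one variable, write
\[
	\Theta_g(z)=\Bigl(\int_0^{z_1}e^{g(\zeta)}d\zeta,\ e^{g(z_1)}z_2,\ \ldots,\ e^{g(z_1)}z_n\Bigr).
\]
Choose a continuous real function $h\le0$ on $Q_1(2\delta)\cup J$ which vanishes on $Q_1(2\delta)$ and satisfies
$Te^{h}<\delta/2$ on $J\setminus I(3\delta)$.

Let $z\in\Psi_k^{-1}(B)\cap H$, so that $z_1\in J$. Integrating along $J$, we see that the first component of $\Theta_h(z)$
lies in $I(7\delta/2)$. For $j\ge2$, the $j$-th component lies in $Q_j(3\delta)$.
If $z_1\in I(3\delta)$, this follows from \eqref{eq:thin}, because $0<e^h\le1$ and $Q_j(3\delta)$ is convex and contains $0$.
If $z_1\notin I(3\delta)$, it holds because that component has modulus less than $\delta/2$.

The set $Q_1(2\delta)\cup J$ has connected complement. By Mergelyan's theorem, $h$ is a uniform limit of polynomials on it.
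In view of \eqref{eq:delta}, we can choose a polynomial $g$ such that the map $\Theta_k:=\Theta_g$ satisfies
\begin{equation}\label{eq:wall}
	\Theta_k\bigl(\Psi_k^{-1}(B)\cap H\bigr)\subset U,\qquad
	|\Theta_k-\Id|<1/k\ \text{ on }\textstyle\prod_jQ_j(2\delta).
\end{equation}
The map $\Theta_k$ is entire, and its Jacobian determinant $e^{ng(z_1)}$ has no zeros. Put
\[
	u_k=\Theta_k\circ\Psi_k^{-1}\ \text{ on }B,\qquad
	c_k=\sign\re(\lambda\circ\Psi_k^{-1})\ \text{ on }B\setminus u_k^{-1}(U).
\]
By \eqref{eq:wall}, the function $\re(\lambda\circ\Psi_k^{-1})$ has no zeros on $B\setminus u_k^{-1}(U)$.
Hence $(u_k,c_k)\in\Dscr_U(B)$. Let $\Theta_k^{-1}$ be the branch of the inverse on $W$ which is close to the identity.
Then $\kappa_k=\Psi_k\circ\Theta_k^{-1}\to\Id$ on $W$, and $u_k\circ\kappa_k=\Id$.
By \eqref{eq:away}, for large $k$ we also have
$c_k\circ\kappa_k=\sign\re(\lambda\circ\Theta_k^{-1})=\sign\re\lambda$ on $W\setminus U$.
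So $\kappa_k^*(u_k,c_k)=d_U$, and $H$ splits $K$.

Suppose now that a structure $s$ defined near a box is not extendable from it. Bisect a longest edge.
By Lemma \ref{lem:union}, $s$ is not extendable from one of the two halves.
Repeating this, we obtain boxes which shrink to a point and from which $s$ is not extendable.
They eventually lie in an admissible neighborhood of that point, given by Lemma \ref{lem:point}. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:convex}
Every compact convex set in $\C^n$ is good.
\end{proposition}

\begin{proof}
For $0\le m\le n$, let $\Kcal_m$ be the class of products $P\times Q$, where $P\subset\C^m$ is compact and convex
and $Q\subset\C^{n-m}$ is a box. The sets in $\Kcal_0$ are good by Lemma \ref{lem:box}.
Assume that those in $\Kcal_{m-1}$ are good. We treat $\Kcal_m$ in two steps.

{\em Step 1: sets $C=P\times Q\in\Kcal_m$ with $P$ in a real affine hyperplane of $\C^m$.}
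After an affine change of the first $m$ coordinates, $z_1$ is real on $C$, with range $[a,b]$.
Write $z=(z_1,w)$ and $C_t=\{w:(t,w)\in C\}$.

We claim that $H=\{\re z_1=t\}$ splits $C$ for each $t\in[a,b]$. We may assume that $t=0$ and $0\in C_0$.
Let $U$ be an open set containing $C\cap H=\{0\}\times C_0$. Choose a compact neighborhood $G=P'\times Q'$ of $C_0$ in
$\C^{n-1}$, with $P'\subset\C^{m-1}$ convex and $Q'$ a box, such that $\{0\}\times G\subset U$.
We have $C_t\subset G$ for small $|t|$, the sets $C_t$ are uniformly bounded, and $0$ is an interior point of $G$.
Hence, for large $M>0$, the automorphism
\[
	\Theta(z_1,w)=\bigl(z_1,\ e^{Mz_1^2}w\bigr)
\]
maps $[a,b]\times G$ onto a set $L$ containing $C$. Up to the order of the coordinates, $[a,b]\times G$ belongs to
$\Kcal_{m-1}$. So $L$ is good. Since $L\cap H=\{0\}\times G\subset U$, the structure $d_U$ is defined near $L$.
It is therefore extendable from $L$, and hence from $C$. This proves the claim.

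The two halves of $C$ are sets of the same kind as $C$. Each slice $\{t\}\times C_t$ is good, since it belongs
to $\Kcal_{m-1}$ up to the order of the coordinates. Repeated bisection of $[a,b]$, as at the end of the previous proof,
now shows that $C$ is good.

{\em Step 2: the general case.} Every set in $\Kcal_m$ has a neighborhood basis of polytopes
\[
	K=\{z\in Q:\re\lambda_i(z)\le0,\ i=1,\ldots,l\},
\]
where $Q$ is a box in $\C^n$ and the $\lambda_i$ are nonconstant affine functions of $z_1,\ldots,z_m$.
It suffices to prove that these polytopes are good. We use induction on $l$; the case $l=0$ is Lemma \ref{lem:box}.

Let $s$ be a structure near $K$. Enlarge the box and relax the inequalities slightly. This gives a polytope
$A^-=L\cap\{\re\lambda\le0\}$ which contains $K$ in its interior and lies in the domain of $s$. Here $L$ is defined by
$l-1$ inequalities, and $\lambda-\lambda_l$ is constant. Put $A^+=L\cap\{\re\lambda\ge0\}$.
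By Step 1, $A^-\cap A^+$ is good or empty. Lemma \ref{lem:bump} gives structures $s_k$ near $L$ and maps
$\phi_k\to\Id$ near $A^-$ with $\phi_k^*s_k=s$.

Fix a neighborhood $W$ of $K$ which is relatively compact in the interior of $A^-$. Then $\phi_k(W)\subset L$ for large $k$.
By induction, each $s_k$ is extendable from $L$. Composing $\phi_k$ with the resulting maps shows that $W$ is admissible for $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:runge}]
By Proposition \ref{prop:convex}, there is a neighborhood $W_1$ of $K$ which is admissible for $s_1=\Fcal$.
Choose an open set $W=W_0$ with $K\subset W_0\Subset W_1$, and balls $W_j$ $(j\ge2)$ which exhaust $\C^n$ and satisfy
$W_{j-1}\Subset W_j$. Let $\epsilon_j$ be given by Lemma \ref{lem:limit}.
Inductively, we find foliations $s_{j+1}$ near $\ol W_{j+1}$ and maps $\phi_j$ as in that lemma.
For $j=1$ this uses the admissibility of $W_1$, and for $j\ge2$ it uses that $\ol W_j$ is good.
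The lemma gives a foliation $\Fcal'=s$ of $\C^n$ and the map $\phi=\Phi_1$.
By the Cauchy estimates, $\phi$ and $\phi^{-1}$ tend to the identity in the $C^1$ norm on $K$ as $\epsilon\to0$.
This gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{th:hprinciple}}\label{sec:hprinciple}

We make the formal foliation holonomic on larger and larger sublevel sets of an exhaustion function.
The groupoid $\Gamma$ is fixed and is omitted from the terminology.
Embed $X$ as a closed submanifold of a Euclidean space, and let $\pi$ be a holomorphic retraction of a neighborhood onto $X$
\cite[Theorem 3.3.3]{F17}.

Suppose that a formal foliation is given on $X$, and that a homotopy of it is given over an open neighborhood $O$ of a compact set $A$.
Pull the homotopy back by $(x,t)\mapsto(x,\chi(x)t)$, where $\chi\colon O\to[0,1]$ has compact support and equals $1$ near $A$.
The result extends to a homotopy over $X$. So it is enough to construct homotopies near the compact sets of interest.

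Suppose that a formal foliation equals a foliation $\Fcal$ near $A$. A homotopy starting at it is {\em $\epsilon$-small on $A$}
if over a neighborhood of $A$ it has the form $\psi_t^*\Fcal$. Here $\psi_t$ is a continuous family of injective holomorphic maps
with $\psi_0=\Id$ and $\dist(\psi_t,\Id)<\epsilon$. More precisely, the $\Gamma$-structure is the pullback of $\Fcal$
by $(x,t)\mapsto\psi_t(x)$, and the bundle map is the differential in $x$.
If each of finitely many consecutive homotopies can be chosen arbitrarily small on $A$, then so can their concatenation.

\begin{lemma}\label{lem:noncritical}
Let $\rho$ be a smooth strongly plurisubharmonic function on an open set in $X$. Assume that $A'=\{\rho\le b\}$ is compact
and that $\rho$ has no critical values in $[a,b]$. A formal foliation which is holonomic near $A=\{\rho\le a\}$ can be made
holonomic near $A'$ by a homotopy that is arbitrarily small on $A$.
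\end{lemma}

\begin{proof}
Let $\Fcal$ be the given foliation, defined near $A_0=\{\rho\le a'\}$ for some $a'\in(a,b)$.
By \cite[Lemma 5.10.3]{F17}, there are compact strongly pseudoconvex domains $A_0\subset A_1\subset\cdots\subset A_l=A'$
such that $A_{i+1}=A_i\cup B_i$, with $B_i$ compact and $A_i\cap B_i$ convex in holomorphic coordinates near $B_i$.
Apply Proposition \ref{prop:convex} and Lemma \ref{lem:bump} to each of these $l$ bumps.
We obtain a foliation $\Fcal'$ near $A'$ such that $\Fcal'=\psi^*\Fcal$ on a fixed neighborhood of $A$, with $\psi$ as close
to the identity as we wish. Near $A$, the maps $\psi_t=\pi\circ((1-t)\Id+t\psi)$ give a small homotopy.
After this homotopy, the formal foliation equals $\Fcal'$ on a neighborhood $O$ of $A$.

The gradient flow of $\rho$ gives a homotopy $r_t$ of maps of a neighborhood of $A'$ into itself such that $r_0=\Id$,
each $r_t$ is the identity on a fixed neighborhood of $A$, and $r_1$ has values in $O$.
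Cover $r_t$ by complex linear isomorphisms of tangent spaces, using parallel transport.
Pull back both the formal foliation and $\Fcal'$ by these data. At $t=1$ the two pullbacks coincide.
So the formal foliation is homotopic to $\Fcal'$ near $A'$, by a homotopy which is constant near $A$.
\end{proof}

To cross a critical level, we represent formal foliations by maps to a foliated manifold.
The first of the next two lemmas is a holomorphic form of Haefliger's graph construction \cite{H70,H71}.

\begin{lemma}\label{lem:graph}
Let $\Hcal$ be a $\Gamma$-structure on $X$, and let $L\subset X$ be compact. There are a neighborhood $V$ of $L$,
a complex manifold $Z$ with a $\Gamma$-foliation $\Gcal$, and a continuous map $\sigma\colon V\to Z$ with
$\sigma^*\Gcal=\Hcal|_V$. The map $\sigma$ is holomorphic and transverse to $\Gcal$ on every open set where $\Hcal$ is a foliation.
\end{lemma}

\begin{proof}
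Let $(U_i,f_i,\gamma_{ij})$ be a cocycle for $\Hcal$. Cover $L$ by finitely many open sets $V_i\Subset U_i$, let $V$ be their union,
and let $\{\chi_i\}$ be a subordinate partition of unity on $V$. By compactness there are $r_0>0$ and $c>1$ with the following property.
For $x\in\ol V_i\cap\ol V_j$, the germ $\gamma_{ji}(x)$ is represented on the ball $\{|y-f_i(x)|<r_0\}$ by a $c$-bi-Lipschitz element of the
pseudogroup. These representatives are locally independent of $x$. By the identity principle, the cocycle relations hold on the
balls of radius $r_0/c$. For $x\in V_i$ and $|y-f_i(x)|<r_0/c$, put
\[
	h_i(x,y)=\sum_j\chi_j(x)\,|\gamma_{ji}(x)(y)-f_j(x)|\ \ge\ c^{-1}|y-f_i(x)| .
\]
Let $Z_i\subset V_i\times\C^q$ be the open set where $h_i<r_0/c^3$. The map $(x,y)\mapsto(x,\gamma_{ji}(x)(y))$ is holomorphic
and pulls $h_j$ back to $h_i$. It therefore identifies the parts of $Z_i$ and $Z_j$ over $V_i\cap V_j$.
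Let $Z$ be the resulting manifold. It is Hausdorff, since it projects to $V$ and its part over $V_i$ is $Z_i$.
The projections $Z_i\to\C^q$ define $\Gcal$, and the maps $x\mapsto(x,f_i(x))$ define $\sigma$.
\end{proof}

The following stability statement plays the role that Moser's method has in \cite{AF}.

\begin{lemma}\label{lem:stable}
Let $O\subset X$ be a Stein open set, let $W\Subset O$ be open, and let $\sigma\colon O\to Z$ be a holomorphic map transverse to a
$\Gamma$-foliation $\Gcal$. For every holomorphic map $\sigma'\colon O\to Z$ close enough to $\sigma$, there is an injective holomorphic map
$\psi\colon W\to O$ with $\psi^*\sigma^*\Gcal=(\sigma')^*\Gcal$. It depends continuously on $\sigma'$ and is the identity for $\sigma'=\sigma$.
\end{lemma}

\begin{proof}
Choose a holomorphic subbundle $N\subset TO$ complementary to the tangent bundle of $\sigma^*\Gcal$.
Let $y$ be a defining submersion of $\Gcal$ near $\sigma(x)$. The map $N_x\ni v\mapsto y(\sigma(\pi(x+v)))$ is biholomorphic near $v=0$.
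By the implicit function theorem and compactness, the equation
\[
	y\bigl(\sigma(\pi(x+v))\bigr)=y(\sigma'(x))
\]
has a unique small solution $v(x)\in N_x$ for $x$ near $\ol W$. It is holomorphic in $x$ and continuous in $\sigma'$.
It does not depend on $y$, because two defining submersions differ by a biholomorphic germ.
Put $\psi(x)=\pi(x+v(x))$. Then $y\circ\sigma\circ\psi=y\circ\sigma'$ locally, which proves the lemma.
\end{proof}

Let $\rho$ be a strongly plurisubharmonic Morse exhaustion function on $X$. Assume that each level contains at most one critical point,
and that $\rho$ has the quadratic normal form \cite[(6.1)]{F03} near each of them.
Let $p$ be a critical point, and subtract a constant so that $\rho(p)=0$. We use the following facts from \cite[Lemma 6.7]{F03}.

For small $c_0>0$, there is a closed disc $\Delta=\{x\in\R^\mu\times\{0\}:|x|^2\le c_0\}\subset\R^n$ in a holomorphic chart centered at $p$,
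where $\mu$ is the Morse index, such that $\rho=-|x|^2$ on $\Delta$. There are also a number $t_0\in(0,c_0)$ and a smooth strongly
plurisubharmonic function $\tau$ on $\{\rho<3c_0\}$, with no critical values in $(0,2c_0]$, such that
\begin{equation}\label{eq:tau}
\begin{gathered}
	\{\rho\le-c_0\}\cup\Delta\ \subset\ S:=\{\tau\le0\}\ \subset\ \{\rho\le-t_0\}\cup\Delta,\\
	\{\rho\le c_0\}\ \subset\ \{\tau\le2c_0\}\ \Subset\ \{\rho<3c_0\}.
\end{gathered}
\end{equation}
(If $\mu=0$, take $\tau=2\rho$ on the component of $p$ and $\tau=\rho+c_0$ on the other components.)

\begin{lemma}\label{lem:handle}
A formal foliation which is holonomic near $\{\rho\le-t_0\}$ can be made holonomic near $S$ by a homotopy that is
arbitrarily small on $\{\rho\le-c_0\}$.
\end{lemma}

\begin{proof}
Choose $-t_0<a<b<b'<0$ such that the formal foliation $(\Hcal,\theta)$ is holonomic near $\{\rho\le b'\}$.
Let $\sigma\colon V\to Z$ and $\Gcal$ be given by Lemma \ref{lem:graph} for $L=\{\tau\le2c_0\}$.
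Let $\Rcal$ be the set of complex linear $1$-jets of maps $V\to Z$ that are transverse to $\Gcal$.
It is open in the bundle of all complex linear $1$-jets.
A continuous section of $\Rcal$ determines a formal foliation, and a homotopy of sections determines a homotopy of formal foliations.
Using a partition of unity, lift $\theta$ to a complex linear bundle map $\ell\colon TV\to\sigma^*TZ$ which equals $d\sigma$ near $\{\rho\le b'\}$.
Then $(\sigma,\ell)$ is a section of $\Rcal$ which determines $(\Hcal,\theta)$.

{\em Step 1: convex integration.} Let $\Sigma\subset V$ be an open neighborhood of $\Delta$ in the subspace $\R^n$ of the chart.
A real linear map on $T_x\Sigma$ extends uniquely to a complex linear map on $T_xX$.
So $\Rcal$ is also an open first order differential relation for maps $\Sigma\to Z$.

This relation is ample. Indeed, fix the values of a linear map on a hyperplane of $T_x\Sigma$.
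The values on a transverse vector that lead to a jet in $\Rcal$ form the empty set, the whole tangent space of $Z$, or the
complement of a complex hyperplane. In the last two cases this set is connected and its convex hull is the whole space.

Open ample relations satisfy the relative h-principle, by Gromov's theorem (see \cite[Section 2.4]{Gr} or \cite[Theorem 18.4.1]{EM}).
Hence $(\sigma,\ell)|_\Sigma$ is homotopic in $\Rcal$, relative to $\Sigma\cap\{\rho\le b'\}$, to the $1$-jet of a $C^1$ map
$\sigma_1\colon\Sigma\to Z$. Extend $\sigma_1$ by $\sigma$ over $\{\rho<b'\}$.

{\em Step 2: holomorphic approximation.} The compact sets $S$ and $S_0=S\cap\{\rho\le a\}$ are sublevel sets of plurisubharmonic functions
on the Stein manifold $\{\tau<2c_0\}$, so they are holomorphically convex. By \eqref{eq:tau}, their difference is the totally real open disc
$\Delta\cap\{\rho>a\}$. For such a pair, the graph over $S$ of a map which is holomorphic near $S_0$ and of class $C^1$ on $S\setminus S_0$
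has a Stein neighborhood \cite[Lemma 3.3]{F04}. Apply this to $\sigma_1$, and embed the Stein neighborhood in some $\C^M$.
Near $S$ we can then write
\[
	\sigma_1=\Pi\circ F\quad\text{on }\{\rho<b'\}\cup\Sigma .
\]
Here $F$ has values in $\C^M$, is holomorphic where $\rho<b'$, and is of class $C^1$ on $\Sigma$.
The map $\Pi$ is a holomorphic retraction followed by the projection to $Z$, and it is defined on a neighborhood of $F(S)$.

Let $\chi$ be a smooth cutoff function on $\R^n$ which equals $1$ near $\Delta$ and is supported in the part of $\Sigma$ where $F$ is defined.
Consider the entire maps
\[
	G_k(z)=c_k\int_{\R^n}\chi(\xi)F(\xi)\,e^{-k\sum_j(z_j-\xi_j)^2}\,d\xi,\qquad
	c_k^{-1}=\int_{\R^n}e^{-k|\xi|^2}d\xi .
\]
They converge to $\chi F$ in $C^1(\R^n)$. They also converge to $F$ uniformly on a complex neighborhood of each point
$x_0\in\Delta\cap\{\rho\le b\}$. To see this, let $z=x+\ii y$ be close to $x_0$, and move the contour to $\xi+\ii\beta(\xi)y$.
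Here $\beta$ is a cutoff function which equals $1$ near $x_0$ and is supported where $\chi F$ is real analytic.
Where $\beta=1$, the kernel is the real Gaussian in $x-\xi$. Elsewhere it is exponentially small.

Put $\Omega=\{\tau<c\}$, $\Omega^-=\Omega\cap\{\rho<b\}$ and $\Omega^+=\Omega\cap\{\rho>a\}$.
By \eqref{eq:tau}, for small $c>0$ the map $F$ is defined on $\Omega^-$, the set $\Omega^+$ lies in the chart, and
$G_k\to F$ uniformly on $\Omega^-\cap\Omega^+$. Since $\Omega$ is Stein, Cartan's Theorem B and the open mapping theorem give
holomorphic maps $v_k^\pm\colon\Omega^\pm\to\C^M$ which tend to zero locally uniformly and satisfy $F-G_k=v_k^+-v_k^-$ on the intersection.
Define $F_k$ on $\Omega$ by $F_k=F+v_k^-$ on $\Omega^-$ and $F_k=G_k+v_k^+$ on $\Omega^+$.
Then $F_k\to F$ locally uniformly on $\Omega^-$. Along $\Delta$, the $1$-jets of $F_k$ converge uniformly to the complexified $1$-jet of $F|_\Sigma$.

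{\em Step 3: the homotopy.} Let $A\subset\Omega^-$ be a compact neighborhood of $S_0$, so that $S\subset A\cup\Delta$.
Over $A\cup\Delta$, join the $1$-jet of $F$ to that of $F_k$ by a straight line, and compose with $\Pi$.
For large $k$ this path stays in $\Rcal$. Precede it by the homotopy of Step 1, which is constant over $A$.
We get a homotopy in $\Rcal$ over $A\cup\Delta$ from $(\sigma,\ell)$ to the $1$-jet of the holomorphic map $\Pi\circ F_k$.
Both end sections are defined near $A\cup\Delta$. As $\Rcal$ is open in a fibre bundle whose fibre is a manifold, the homotopy extends
to a neighborhood of $A\cup\Delta$ with the same ends.

Over the interior of $A$, this homotopy consists of the $1$-jets of the holomorphic maps $\Pi\circ((1-t)F+tF_k)$.
These tend to $\sigma$ as $k\to\infty$, uniformly in $t$. The set $\{\rho\le-c_0\}$ has a Stein neighborhood in $A$.
Lemma \ref{lem:stable} and its proof therefore show that the induced homotopy of formal foliations is arbitrarily small on $\{\rho\le-c_0\}$.
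\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hprinciple}]
Since $K$ is $\Oscr(X)$-convex, we can choose an exhaustion function $\rho$ of the above kind such that $\rho<0$ on $K$,
zero is a regular value, and $(\Hcal,\theta)$ is holonomic near $\{\rho\le0\}$; see \cite[Section 4]{F04}.
Choose regular values $0=a_1<a_2<\cdots\to\infty$, and put $A_j=\{\rho\le a_j\}$.

A formal foliation which is holonomic near $A_j$ can be made holonomic near $A_{j+1}$ by a homotopy that is arbitrarily small on $A_j$.
Between critical levels this is Lemma \ref{lem:noncritical}. At a critical level, use the normalization of \eqref{eq:tau}.
Lemma \ref{lem:noncritical} takes us from $\{\rho\le-c_0\}$ to $\{\rho\le-t_0\}$.
Lemma \ref{lem:handle} takes us to a neighborhood of $S$, which contains $\{\tau\le c\}$ for some $c\in(0,2c_0)$.
Finally, Lemma \ref{lem:noncritical} for the function $\tau$ takes us to $\{\tau\le2c_0\}\supset\{\rho\le c_0\}$.
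All three homotopies can be chosen arbitrarily small on $\{\rho\le-c_0\}$.

Choose open sets $W_j$ such that $K\subset W=W_0\Subset W_1$ and, for $j\ge1$, $W_j\Subset\mathring A_j$ and $A_j\subset W_{j+1}$.
By induction we obtain a sequence of consecutive homotopies. The $j$-th one starts at a formal foliation that equals a foliation
$\Fcal_j$ near $A_j$, and it has the form $(\psi_t^j)^*\Fcal_j$ near $A_j$. In particular, $\Fcal_{j+1}=(\psi_1^j)^*\Fcal_j$ there.
We take these homotopies so small that Lemma \ref{lem:limit} applies to $s_j=\Fcal_j|_{W_j}$ and $\phi_j=(\psi_1^j)^{-1}|_{W_j}$.
This gives a $\Gamma$-foliation $\Fcal'$ of $X$ and the required map $\phi=\Phi_1$.

It remains to see that $\Fcal'$ is homotopic to $(\Hcal,\theta)$. Run the $j$-th homotopy over the interval $[t_j,t_{j+1}]$, where $t_j=1-2^{1-j}$.
Over $W_{j-1}\times[t_j,1)$, the concatenation is the pullback of $\Fcal_j$ by the family formed by the maps
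\[
	\psi_1^j\circ\cdots\circ\psi_1^{m-1}\circ\psi_t^m=(\phi_{m-1}\circ\cdots\circ\phi_j)^{-1}\circ\psi_t^m,
	\qquad m\ge j,\ t\in[0,1].
\]
These are defined on $W_{j-1}$ if the homotopies are small enough, and they converge to $\Phi_j^{-1}$ as $m\to\infty$, uniformly in $t$.
So the homotopy extends over $W_{j-1}\times[t_j,1]$, with end $(\Phi_j^{-1})^*\Fcal_j=\Fcal'$.
The extensions for different $j$ agree on overlaps, because $\Fcal_{j+1}=(\psi_1^j)^*\Fcal_j$.
Their transition germs are uniquely determined, since the defining maps are submersions in $x$.
Together with the concatenation over $X\times[0,1)$, they form a homotopy from $(\Hcal,\theta)$ to $\Fcal'$.
\end{proof}

\section{Subbundles homotopic to integrable ones}\label{sec:subbundles}

\begin{proof}[Proof of Corollary \ref{cor:subbundle}]
Homotopic subbundles have isomorphic quotients, so (a) implies (b) with $Z=X$.
By the defining property of the classifying space \cite{H71}, condition (c) says that $TX/E\cong\nu(\Hcal)$ for some
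$\Gamma_q^\C$-structure $\Hcal$ on $X$. Taking $\Hcal=f^*\Gcal$ shows that (b) implies (c).
If (c) holds, let $\theta\colon TX\to TX/E\cong\nu(\Hcal)$ be the quotient map.
By Theorem \ref{th:hprinciple}, the formal foliation $(\Hcal,\theta)$ is homotopic to a foliation $\Fcal'$.
The kernels of the bundle maps in this homotopy join $E$ to $T\Fcal'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:low}]
The Stein surface $Y=\{z\in\C^3:z_1^2+z_2^2+z_3^2=1\}$ is homotopy equivalent to $\CP^1$.
Let $\Lambda$ be the holomorphic line bundle on $Y$ that corresponds to $\Oscr(1)$ under a homotopy equivalence.
Complex vector bundles of a given rank on a $2$-sphere are classified by $c_1$. The Oka--Grauert principle therefore gives a holomorphic splitting
\[
	TY\cong\Lambda\oplus(\det TY\otimes\Lambda^{-1}).
\]
The second summand is tangent to a foliation of $Y$ by curves, and the normal bundle of this foliation is $\Lambda$.

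Let $d\le4$, and let $L$ be a complex line bundle on $X$ with $c_1(L)^2=0$ in $H^4(X;\Z)$.
The only obstruction to a nowhere vanishing section of $L\oplus L$ is its Euler class $c_1(L)^2$.
So $L$ is generated by two continuous sections. It is thus a pullback of $\Oscr(1)$ from $\CP^1$, and hence a pullback of $\Lambda$ from $Y$.
Corollary \ref{cor:subbundle} now gives the first assertion of (ii).
The second one follows from Bott's vanishing theorem \cite{B}, by which $c_1(\nu(\Fcal))^2=0$ in $H^4(X;\C)$ for every holomorphic
foliation $\Fcal$ of codimension one.

If $d=3$, then $TX/E$ is the sum of a line bundle $L$ and a trivial bundle of rank $q-1$, and $c_1(L)^2=0$ for dimension reasons.
Condition (b) of Corollary \ref{cor:subbundle} holds with $Z=Y\times\C^{q-1}$, foliated by the above curves in the slices $Y\times\{w\}$.
This proves (i).
\end{proof}

\end{document}
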